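# Rejection Odds Without Invariance: A Frequentist Justification for Objective Bayesian Comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Most experiments compare groups, and most comparisons involve nuisance parameters. Objective Bayesian answers are known to have an exact frequentist justification when invariance removes those parameters. This excludes both two proportions and two normal means with unequal variances. We show that the justification extends to these problems, as an inequality that holds at every sample size. For any linear comparison of any number of binomial or Poisson experiments, on the usual link scales, an explicit objective prior gives a posterior error probability that is a valid $p$-value. The same prior gives a Bayes factor whose null expectation is at most one. This proves, for count data, the coverage conjecture of Fay, Proschan, and Brittain (2015). A separate argument proves Robinson's (1976) conjecture that the Behrens–Fisher solution is conservative, and extends it to any number of groups.

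## 1 Introduction

A scientist who rejects a null hypothesis would like to say how strongly the data support the rejection. Readers would like such statements to be reliable whatever the unknown parameters happen to be. Bayarri, Benjamin, Berger, and Sellke (2016) showed that the Bayes factor $R_{post}$ can serve both purposes. For a rejection region $\mathcal R$,

$$E[R_{post}\mid H_0,\mathcal R]=\frac{\text{average power}}{\text{Type I error}}. \tag{1}$$

Their identity requires a null hypothesis that is simple, or that invariance makes simple. Many routine comparisons are of neither kind. Our goal is to find what frequentist guarantees objective Bayesian answers retain in such comparisons.

We consider $k$ independent experiments with parameters $\theta_1,\dots,\theta_k$, and an effect

$$\psi(\theta)=c_1\theta_1+\dots+c_k\theta_k,\qquad c_i\ne0 .$$

Risk differences, log risk ratios, log odds ratios, stratified averages and interactions all have this form. The alternative is $\psi>\psi_0$. The null hypothesis is either directional, $\psi\le\psi_0$, or precise, $\psi=\psi_0$. We address three questions:

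1. For count data, does rejecting when the posterior probability of $\psi\le\psi_0$ is at most $\alpha$ control the Type I error at level $\alpha$?
2. For count data, does the Bayes factor against $\psi=\psi_0$ obey a version of (1) at every value of the nuisance parameters?
3. For normal means with unknown and unequal variances, does the posterior of Fisher and Jeffreys control the Type I error?

All three answers are yes. In Section 2 we describe the reports and the one structural condition that we need. In Section 3 we answer the first two questions, and in Section 4 the third. In Section 5 we show that little is lost in the inequalities and that the condition cannot simply be dropped. Section 6 summarizes the implications for practice. Proofs are in the appendices.

The posterior distributions we study are not new. Altham (1969) showed that, for two proportions and a null difference of zero, the posterior probability equals the $p$-value of Fisher's exact test. Fay, Proschan, and Brittain (2015) used the same distributions at all null values to form "melded" confidence intervals, and conjectured from numerical evidence that coverage is guaranteed. Robinson (1976) had made the corresponding conjecture for the Behrens–Fisher problem. The theory of matching priors, beginning with Welch and Peers (1963), gives such agreement asymptotically.

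Statistics with null expectation at most one are now called e-values. Invariant Bayes factors are examples (Dass and Berger, 2003; Pérez-Ortiz et al., 2024). Without invariance, Grünwald, de Heide, and Koolen (2024) obtain e-values by optimizing the null prior, which then generally depends on the sample size and the alternative; see also Turner, Ly, and Grünwald (2024) and Hao and Grünwald (2024). Our nuisance prior depends only on the signs of the $c_i$.

Our main proof borrows a strategy from the proof of Gaffke's (2005) conjecture by Vlassis and Thomas (2026): dominate a product distribution, one factor at a time, by a distribution on a chain of outcomes. A Poisson limit of their theorem gives Result 1 for positive combinations of Poisson means. What we add is a lemma that merges two whole experiments under a general likelihood ratio condition, together with its use for Bayes factors. We know of no earlier proofs of Results 1–3 in the generality stated, although the argument for Result 3 is short enough that it may have been noticed before.

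## 2 The Post-Experimental Reports: Posterior Odds and Bayes Factors for a Comparison

### 2.1 One Experiment: Two Distributions That Bracket the Likelihood

Let $X$ take values in an interval of integers containing at least two points. Let $\theta$ range over $(a,b)$, where $-\infty\le a<b\le\infty$. Write

$$\ell_x(\theta)=P_\theta(X=x)>0,\qquad F_x(\theta)=P_\theta(X\ge x).$$

Whenever $x-1$ and $x$ are both possible values, assume that $F_x$ rises from 0 to 1 on $(a,b)$ with a positive density $f_x$. Let $V_x$ be a random variable with this distribution. If $x$ is the smallest possible value, put $V_x=a$. If it is the largest, put $V_{x+1}=b$.

After observing $x$, the quantiles of $V_x$ are the classical exact lower confidence limits for $\theta$. The quantiles of $V_{x+1}$ are the upper limits.

**Definition:** The experiment is *interlacing* if each $f_x$ is log-concave, and the ratios

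$$\frac{\ell_x(\theta)}{f_x(\theta)}\qquad\text{and}\qquad\frac{f_{x+1}(\theta)}{\ell_x(\theta)}$$

are nondecreasing in $\theta$ whenever the density involved exists.

**Example 1:** *Proportions.* Let $X$ be binomial with $n$ trials and success probability $\pi=G(\theta)$, where $G$ is a distribution function on $(a,b)$ with a positive log-concave density $G'$. This includes the identity, log, logit, probit and complementary log-log links. Here

$$f_x\propto G^{x-1}(1-G)^{n-x}G',\qquad \frac{\ell_x}{f_x}=\frac{G}{xG'},\qquad \frac{f_{x+1}}{\ell_x}=\frac{(n-x)G'}{1-G}.$$

Both $G$ and $1-G$ inherit log-concavity from $G'$, so the experiment is interlacing.

On the probability scale, $V_x$ is $\mathrm{Beta}(x,n-x+1)$, the posterior under the prior $d\pi/\pi$. Likewise $V_{x+1}$ is the posterior under $d\pi/(1-\pi)$. The point masses at extreme counts are limits of proper posteriors.

**Example 2:** *Rates.* Let $X$ be Poisson with mean $\lambda=\kappa\theta$ or $\lambda=\kappa e^\theta$, where the exposure $\kappa$ is known. Then

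$$f_x\propto\lambda^{x-1}e^{-\lambda}\lambda',\qquad \frac{\ell_x}{f_x}=\frac{\lambda}{x\lambda'},\qquad\frac{f_{x+1}}{\ell_x}=\lambda',$$

so the experiment is interlacing on either scale. The two priors are $d\lambda/\lambda$ and $d\lambda$.

### 2.2 Several Experiments: The Quantities to Report

Take $k$ independent interlacing experiments, possibly of different types, with outcome $x=(x_1,\dots,x_k)$. In each, use the distribution that is less favorable to the alternative. With the $V$'s independent, put

$$\Psi_x=\sum_{c_i>0}c_iV_{i,x_i}+\sum_{c_i<0}c_iV_{i,x_i+1},\qquad p_\mu(x)=\Pr(\Psi_x\le\mu). \tag{2}$$

In Examples 1 and 2, the law of $\Psi_x$ is the posterior distribution of $\psi$. Thus $p_{\psi_0}(x)$ is the posterior probability of the directional null, and the post-experimental odds against it are

$$O_{post}(x)=\frac{1-p_{\psi_0}(x)}{p_{\psi_0}(x)}.$$

The variable $\Psi_x$ either is a constant, possibly $-\infty$, or has a log-concave density $g_x$. In the first case put $g_x\equiv0$. In the second, take $g_x$ continuous on the interior of its support and zero elsewhere.

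For the precise null, let $w$ be any probability distribution on effect sizes $\mu>\psi_0$, chosen before seeing the data. Define

$$R_{post}(x)=\frac{\int g_x(\mu)\,w(d\mu)}{g_x(\psi_0)},\qquad\text{with }0/0=0. \tag{3}$$

When the posterior is proper, $g_x(\mu)$ is proportional to the integral of likelihood times prior over $\{\psi=\mu\}$. So (3) is a Bayes factor formed from an integrated likelihood (Berger, Liseo, and Wolpert, 1999), with the same improper density removing the nuisance parameters under both hypotheses.

**Example 3:** *Two Proportions.* Let $\psi=\pi_1-\pi_2$ and $\psi_0=0$. The prior density is $1/[\pi_1(1-\pi_2)]$, which on the null hypothesis reduces to Haldane's $1/[\pi(1-\pi)]$. Let $w$ be uniform on $(0,1)$. For $x_1>0$ and $x_2<n_2$,

$$R_{post}(x)=\{1-p_0(x)\}\,\frac{B(x_1,\,n_1-x_1+1)\,B(x_2+1,\,n_2-x_2)}{B(x_1+x_2,\;n_1+n_2-x_1-x_2)},$$

where $B$ is the beta function and $p_0$ is Fisher's one-sided $p$-value. For all other outcomes $R_{post}=0$.

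With three successes out of three against none out of three, $p_0=0.05$. The odds against the directional null are $19:1$, but the Bayes factor against exact equality is only $19/6\approx3.2$.

## 3 The Frequentist/Bayesian Synthesis Without Invariance

### 3.1 Posterior Probabilities Control the Type I Error

Call a nonempty rejection region $\mathcal R$ *monotone* if it is closed under raising $x_i$ when $c_i>0$ and under lowering $x_i$ when $c_i<0$. Define its *nominal power function* by

$$\Pi_{\mathcal R}(\mu)=\sup_{x\in\mathcal R}p_\mu(x).$$

For one experiment, this is exactly the power function. For several experiments, the true power also depends on $k-1$ nuisance parameters.

***Result 1:*** For independent interlacing experiments, every monotone $\mathcal R$, and every $\theta$,

$$P_\theta(X\in\mathcal R)\le\Pi_{\mathcal R}(\psi(\theta)). \tag{4}$$

In particular, whenever $\psi(\theta)\le\psi_0$,

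$$P_\theta\{p_{\psi_0}(X)\le\alpha\}\le\alpha\qquad\text{for all }0<\alpha<1. \tag{5}$$

*Proof.* See Appendices 1 and 2.

Thus odds of at least $K:1$ are reported against a true null with probability at most $1/(K+1)$.

The $\alpha$-quantile of $\Psi_X$ can exceed the true $\psi$ only if $p_\psi(X)<\alpha$. It is therefore a lower confidence limit with coverage at least $1-\alpha$. Applying this to $-\psi$ gives an upper limit.

For $k=2$ these are the melded limits of Fay, Proschan, and Brittain (2015). Result 1 proves their conjecture for the difference, ratio and odds ratio of two proportions, and for the difference of two Poisson rates. It does not cover their proposals for medians or censored data.

### 3.2 The Bayes Factor Is a Frequentist Report

***Result 2:*** For independent interlacing experiments, every $w$, every monotone $\mathcal R$, and every $\theta$ with $\psi(\theta)\le\psi_0$,

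$$E_\theta[R_{post}(X)\mid X\in\mathcal R]\le\frac{\int\Pi_{\mathcal R}(\mu)\,w(d\mu)}{P_\theta(X\in\mathcal R)}. \tag{6}$$

In particular, $E_\theta[R_{post}(X)]\le1$.

*Proof.* See Appendices 1 and 2.

Result 2 holds at each value of the nuisance parameters, with no averaging over their prior. It differs from (1) in two ways. It is an inequality, and its numerator is the nominal power, which can exceed the true power when $k\ge2$. Section 5 shows that the identity is recovered in a large-sample limit.

By Markov's inequality, $R_{post}\ge K$ has null probability at most $1/K$. The same is true of the product of such Bayes factors from independent studies. For a two-sided test of $\psi=\psi_0$, one can average the reports for the two directions, and the null expectation remains at most one.

### 3.3 Why the Nuisance Parameters Disappear

Suppose all $c_i=1$. Consider a path through the sample space that raises one count at a time. The distributions of $\Psi_x$ along the path are the confidence distributions of an artificial experiment whose only parameter is $\psi$. In that experiment $p_\psi(x)$ is an exact tail probability, and (3) is at most an averaged likelihood ratio.

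Appendix 1 shows that the expectation of any nonnegative increasing function in the real experiment is at most its expectation along some such path. The path depends on the unknown nuisance parameters. This causes no difficulty, because the reports (2) and (3) do not depend on the path.

## 4 Unknown Variances: The Behrens–Fisher Problem

Now let sample $i$ consist of $n_i\ge2$ observations from $N(\theta_i,\sigma_i^2)$, with all variances unknown. Let $\bar X_i$ and $S_i^2$ be the sample mean and unbiased sample variance. Put

$$\hat\psi=\sum_ic_i\bar X_i,\qquad s_i^2=c_i^2S_i^2/n_i .$$

Under the prior $\prod_i d\theta_i\,d\sigma_i/\sigma_i$, the posterior law of $\psi$ is that of $\hat\psi+\sum_is_iT_i$. Here the $T_i$ are independent Student variables with $n_i-1$ degrees of freedom. The two-sided tail probability is

$$p_{BF}=\Pr\Big(\Big|\sum_is_iT_i\Big|\ge|\hat\psi-\psi_0|\;\Big|\;\text{data}\Big).$$

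Fisher (1935) reached this answer by a fiducial argument and Jeffreys (1940) by a Bayesian one. Bartlett (1936) objected that its rejection probability is not the nominal level. Robinson (1976) found numerically that the discrepancy always seems to be on the safe side, and Tang and Tsui (2007) gave an approximate bound. Tests proved to be conservative, such as that of Banerjee (1960), use other critical values.

***Result 3:*** For every $k$, all sample sizes, all variances, and $0<\alpha<1$,

$$P(p_{BF}\le\alpha)\le\alpha\qquad\text{when }\psi=\psi_0.$$

The supremum of the left side over the variances equals $\alpha$. If $\psi\le\psi_0$ and $\alpha<1/2$, the posterior probability of $\{\psi\le\psi_0\}$ is at most $\alpha$ with probability at most $\alpha$.

*Proof.* See Appendix 3.

Hence every central posterior interval for $\psi$ has at least its stated coverage. The proof uses convexity on a logarithmic scale. That curvature governs the direction of the disagreement between posterior probability and confidence is a familiar theme (Fraser, 2011; Martin, 2024). Result 3 concerns tail probabilities only, and we do not claim an analogue of Result 2 for this model.

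## 5 Choosing the Priors: How Much Is Given Away?

In (2) we chose the less favorable prior in each experiment. Let $q_\mu(x)$ be the posterior probability of $\psi\le\mu$ under the opposite choices. This amounts to moving each count one unit toward the alternative. Below, $\Phi$ is the standard normal distribution function and $z_\alpha$ its upper $\alpha$ point.

***Result 4:*** Let $\psi(\theta)=\psi_0$ and $0<\alpha<1$.

(a) For independent interlacing experiments,

$$P_\theta\{p_{\psi_0}(X)\le\alpha\}\le\alpha\le P_\theta\{q_{\psi_0}(X)<\alpha\}.$$

(b) For the binomial experiments of Example 1, fix $\theta$ and let every $n_i\to\infty$. Put

$$\sigma^2=\sum_i\frac{c_i^2\,G_i(\theta_i)\{1-G_i(\theta_i)\}}{n_i\,G_i'(\theta_i)^2}.$$

Let $w$ be the point mass at $\psi_0+t\sigma$ for a fixed $t>0$, and let $\mathcal R=\{p_{\psi_0}\le\alpha\}$. Then

$$P_\theta(\mathcal R)\to\alpha,\qquad E_\theta[R_{post}\mid\mathcal R]\to\frac{\Phi(t-z_\alpha)}{\alpha}.$$

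*Proof.* See Appendix 4.

By (a), the two Bayesian answers bracket the nominal level at every point of the precise null. The limit in (b) is the limiting power divided by the Type I error, as in (1).

Exactness of the one-sample limits is not enough for Result 1.

**Example 4:** *A Scale That Does Not Interlace.* Take $k$ single trials with success probabilities $\sqrt{\theta_i}$, and test $\sum_i\theta_i\le\alpha^2$. One success gives $p_{\psi_0}=\alpha$, and further successes make it smaller. At $\theta_i=\alpha^2/k$ the Type I error is

$$1-\big(1-\alpha/\sqrt k\big)^k .$$

For $\alpha=0.05$ this is about $0.069$ when $k=2$, and it tends to one as $k\to\infty$.

## 6 Summary: Recommendations for Reporting Comparisons

*1. For a directional hypothesis, report the posterior odds and the posterior limits.* For counts these come from (2), and for normal means from the Behrens–Fisher distribution. Both can be computed by simulating beta, gamma or Student variables. No search over nuisance parameters is needed to secure their frequentist error rates.

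*2. For a precise hypothesis about counts, report the Bayes factor (3).* The weight $w$ can express either prior beliefs or the effect sizes at which power is wanted. Result 2 holds for every choice made in advance.

These guarantees assume that sample sizes and exposures are fixed. They make no claim about optional stopping within a study.

## Appendix 1: Merging Experiments

For positive functions on a common interval, write $\rho\preceq\rho'$ if $\rho'/\rho$ is nondecreasing. Extend such functions by zero outside the interval. We use three standard facts (see Karlin, 1968).

**(A)** If $\rho\preceq\rho'$ are integrable, then after normalization $\rho'$ gives no more mass to $(-\infty,s]$ than $\rho$ does.

**(B)** Let $\varphi$ be a positive log-concave density on $\mathbb R$. If $\rho\preceq\rho'$ are bounded, then $\rho*\varphi\preceq\rho'*\varphi$.

Indeed, the ratio of the convolutions at $u$ is the mean of $\rho'/\rho$ under the density proportional to $\rho(v)\varphi(u-v)$, and this density increases stochastically with $u$. The conclusion also holds when $\rho$ is a point mass at $a$ and $\rho'$ is carried by $[a,\infty)$, because $\varphi(u-v)/\varphi(u-a)$ is nondecreasing in $u$ for $v\ge a$.

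**(C)** Log-concave densities are bounded, and their convolutions are log-concave. A positive log-concave density $f$ on $\mathbb R$ and its distribution function $F$ satisfy $f\preceq F$.

A *ladder* is a finite sequence $f_0,\dots,f_n$ of positive log-concave densities on $\mathbb R$, with distribution functions $F_x$, such that

$$\ell_x:=F_x-F_{x+1}>0,\qquad f_x\preceq\ell_x\preceq f_{x+1}\qquad(0\le x<n).$$

Put $\ell_n=F_n$. Then $\sum_{y\ge x}\ell_y=F_x$. By (C), $f_x\preceq\ell_x$ also holds for $x=n$.

Given $k$ ladders and a point $x$ of the box $\prod_i\{0,\dots,n_i\}$, let $g_x=f_{1,x_1}*\dots*f_{k,x_k}$. Write $p_\mu(x)$ for its distribution function at $\mu$. A *path* $\gamma=(\gamma_0,\gamma_1,\dots)$ runs from the bottom corner of the box to the top corner, raising one coordinate by one at each step.

When coordinate $i$ is raised, the distribution function falls by $\ell_{i,x_i}$ convolved with the other $k-1$ densities. By (B) and (C), the densities $g_{\gamma_0},g_{\gamma_1},\dots$ therefore form a ladder. Denote its $\ell$-functions by $\ell^\gamma_j$. It also follows that $g_x\preceq g_{x'}$ whenever $x\le x'$ coordinatewise.

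**Lemma.** For every $\theta\in\mathbb R^k$ and every nonnegative nondecreasing $h$ on the box, there is a path $\gamma$ with

$$\sum_xh(x)\prod_{i=1}^k\ell_{i,x_i}(\theta_i)\le\sum_jh(\gamma_j)\,\ell^\gamma_j(\theta_1+\dots+\theta_k). \tag{7}$$

*Proof.* The case $k=1$ is an identity. Steps 1–3 treat $k=2$.

Write the two ladders as $(f_x,\ell_x)_{x\le n}$ and $(\tilde f_y,\tilde\ell_y)_{y\le m}$. Put $s=\theta_1$, $\mu=\theta_1+\theta_2$ and $p=p_\mu$. Set $p(x,y)=0$ if $x=n+1$ or $y=m+1$.

We construct a random path, not depending on $h$, for which (7) holds on average. Some realization of the path then satisfies (7).

*Step 1: the random path.* For $1\le x\le n$ and $1\le y\le m$, let

$$C(x,y)=\frac{\int_{-\infty}^sf_x(u)\tilde f_y(\mu-u)\,du}{\int_{-\infty}^\infty f_x(u)\tilde f_y(\mu-u)\,du}.$$

Set $C=1$ when $x=0$ or $y=m+1$, and $C=0$ when $y=0$ or $x=n+1$. The corners $(0,0)$ and $(n+1,m+1)$ are left undefined and are never used. By (A), $C$ is nonincreasing in $x$ and nondecreasing in $y$.

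For $\xi$ uniform on $[0,1)$, let $\gamma(\xi)$ be the set of points of the box with

$$C(x+1,y)\le\xi<C(x,y+1). \tag{8}$$

This set contains $(0,0)$. Suppose that it contains $(x,y)\ne(n,m)$.

- If $\xi<C(x+1,y+1)$, then $x<n$ and $(x+1,y)$ satisfies (8).
- Otherwise $y<m$ and $(x,y+1)$ satisfies (8).

Two points with $x'>x$ and $y'<y$ cannot both satisfy (8), since $C(x',y'+1)\le C(x+1,y)$. Thus $\gamma(\xi)$ has exactly one point on each antidiagonal and is a path.

*Step 2: two inequalities.* For $(x,y)$ in the box,

$$\int_{-\infty}^sf_x(u)\,\tilde\ell_y(\mu-u)\,du\le\{p(x,y)-p(x,y+1)\}\,C(x,y+1), \tag{9}$$

$$\int_{-\infty}^s\ell_x(u)\,\tilde f_y(\mu-u)\,du\ge\{p(x,y)-p(x+1,y)\}\,C(x+1,y). \tag{10}$$

In each, the term in braces is the integral over the whole line. So (9) is immediate if $x=0$ or $y=m$, and (10) is immediate if $x=n$ or $y=0$.

In the other cases use (A). For (9), the ratio $\tilde\ell_y(\mu-u)/\tilde f_{y+1}(\mu-u)$ is nondecreasing in $u$. For (10), the ratio $\ell_x(u)/f_{x+1}(u)$ is nonincreasing.

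*Step 3: summing along the boundary.* Every nonnegative nondecreasing $h$ is a nonnegative combination of indicators of upper sets. It therefore suffices to take $h=1_{\mathcal R}$ for a nonempty upper set $\mathcal R$.

Let $x_*(y)$ be the smallest $x$ in row $y$ of $\mathcal R$, and $y_*(x)$ the smallest $y$ in column $x$. Put

$$Q(u)=\sum_{(x,y)\in\mathcal R}\ell_x(u)\,\tilde\ell_y(\mu-u).$$

The left side of (7) is $Q(s)$, and $Q(u)\le F_0(u)\to0$ as $u\to-\infty$. Differentiate, and telescope along the nonempty rows and columns:

$$Q'(u)=\sum_yf_{x_*(y)}(u)\,\tilde\ell_y(\mu-u)-\sum_x\ell_x(u)\,\tilde f_{y_*(x)}(\mu-u). \tag{11}$$

Now trace the boundary of $\mathcal R$. Start at $v_0=(x_*(m),m+1)$. Step down whenever the point below is in $\mathcal R$, and otherwise step right, ending at $v_L=(n+1,y_*(n))$. All intermediate points lie in $\mathcal R$, and $p(v_0)=p(v_L)=0$.

The downward steps end at the points $(x_*(y),y)$. The rightward steps start at the points $(x,y_*(x))$. Hence the steps correspond exactly to the terms of (11).

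Let $d_j$ be the value of $C$ at the coordinatewise larger of $v_{j-1}$ and $v_j$. Integrating (11) and applying (9) and (10) gives

$$Q(s)\le\sum_{j=1}^L\{p(v_j)-p(v_{j-1})\}\,d_j=\sum_{j=1}^{L-1}p(v_j)\,(d_j-d_{j+1}). \tag{12}$$

Here $d_1=1$ and $d_L=0$. At an intermediate point $v_j=(x,y)$, the value $d_j$ is $C(x,y+1)$ or $C(x,y)$, and $d_{j+1}$ is $C(x,y)$ or $C(x+1,y)$. Therefore

$$C(x+1,y)\le d_{j+1}\le d_j\le C(x,y+1).$$

So the intervals $[d_{j+1},d_j)$ partition $[0,1)$, and by (8), $v_j\in\gamma(\xi)$ whenever $\xi\in[d_{j+1},d_j)$. Thus (12) yields

$$Q(s)\le E_\xi\Big[\max_{v\in\gamma(\xi)\cap\mathcal R}p(v)\Big]=E_\xi\Big[\sum_{j:\,\gamma_j(\xi)\in\mathcal R}\ell_j^{\gamma(\xi)}(\mu)\Big].$$

The equality holds because both expressions in brackets equal $p$ at the first point of the path that lies in $\mathcal R$. This proves the case $k=2$.

*Step 4: induction.* Apply the case $k-1$ to the nonnegative nondecreasing function

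$$(x_1,\dots,x_{k-1})\mapsto\sum_yh(x_1,\dots,x_{k-1},y)\,\ell_{k,y}(\theta_k).$$

This gives a path $\gamma'$ for which the left side of (7) is at most

$$\sum_{j,y}h(\gamma'_j,y)\,\ell^{\gamma'}_j(\theta_1+\dots+\theta_{k-1})\,\ell_{k,y}(\theta_k).$$

Apply the case of two ladders to the ladder of $\gamma'$ and the $k$th ladder. A path in $(j,y)$ gives a path $(\gamma'_j,y)$ in the original box with the same densities, and (7) follows. ∎

## Appendix 2: Proofs of Results 1 and 2

*Reduction to $c_i=1$.* Replacing $(X,\theta)$ by $(-X,-\theta)$ turns the lower variable at the observed outcome into $-V_{x+1}$. It also exchanges the two ratio conditions, and so preserves interlacing. Multiplying $\theta$ by a positive constant preserves it as well. We may therefore assume that every $c_i=1$, so that monotone regions are upper sets.

*Reduction to ladders.* We have $\Psi_x=-\infty$ exactly when some $x_i$ is the smallest outcome of an experiment with $a_i=-\infty$. If $\mathcal R$ contains such an $x$, then (4) is trivial. Such outcomes also contribute zero to $E_\theta[R_{post}1_{\mathcal R}]$. We may discard them in both proofs.

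Let $J$ be a finite box of the remaining outcomes. Add an independent $N(0,\varepsilon^2)$ variable to each $V_{i,x_i}$. By (B) and (C), each experiment restricted to its side of $J$ becomes a ladder. Mark its quantities by a superscript $\varepsilon$.

As $\varepsilon\to0$, $\ell^\varepsilon_{i,x_i}(\theta_i)$ tends to $P_{\theta_i}(X_i=x_i)$, except at the top of the ladder, where it tends to $P_{\theta_i}(X_i\ge x_i)$. Hence

$$\lim_{\varepsilon\to0}\prod_i\ell^\varepsilon_{i,x_i}(\theta_i)\ge P_\theta(X=x)\qquad(x\in J). \tag{13}$$

Put $A=\sum_ia_i$, so that $A<\psi(\theta)$. For $x\in J$, either $\Psi_x$ equals $A$, or it has a density whose support has left endpoint $A$. In both cases $p^\varepsilon_\mu(x)\to p_\mu(x)$ for every $\mu>A$.

*Result 1.* Take $J$ large enough to meet $\mathcal R$. The Lemma with $h=1_{\mathcal R}$ gives

$$\sum_{x\in\mathcal R\cap J}\prod_i\ell^\varepsilon_{i,x_i}(\theta_i)\le\max_{x\in\mathcal R\cap J}p^\varepsilon_{\psi(\theta)}(x).$$

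Let $\varepsilon\to0$, use (13), and then let $J$ increase. This proves (4).

The region $\{p_{\psi_0}\le\alpha\}$ is empty or monotone, because each $V_{i,x_i}$ increases stochastically with $x_i$. Its nominal power is at most $\alpha$ at every $\mu\le\psi_0$. This proves (5).

*Result 2.* Fix $\mu>\psi_0$ and take

$$h(x)=1_{\mathcal R}(x)\,\frac{g^\varepsilon_x(\mu)}{g^\varepsilon_x(\psi_0)}.$$

This is nondecreasing, since $g^\varepsilon_x\preceq g^\varepsilon_{x'}$ for $x\le x'$. With the path supplied by the Lemma,

$$
\begin{aligned}
\sum_{x\in J}h(x)\prod_i\ell^\varepsilon_{i,x_i}(\theta_i)
&\le\sum_jh(\gamma_j)\,\ell^\gamma_j(\psi(\theta))
\le\sum_jh(\gamma_j)\,\ell^\gamma_j(\psi_0)\\
&\le\sum_{j:\,\gamma_j\in\mathcal R}\ell^\gamma_j(\mu)
\le\max_{x\in\mathcal R\cap J}p^\varepsilon_\mu(x).
\end{aligned}
$$

The second inequality follows by summation by parts, since $h(\gamma_j)$ is nonnegative and nondecreasing and each tail sum of the $\ell_j^\gamma$ is a distribution function. The third uses $g^\varepsilon_{\gamma_j}\preceq\ell^\gamma_j$.

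If $g_x(\mu)>0$, then both $\mu$ and $\psi_0$ are interior to the support of $g_x$, because $A<\psi_0<\mu$. The smoothed ratio then converges to $g_x(\mu)/g_x(\psi_0)$. If $g_x(\mu)=0$, the unsmoothed ratio is zero by our convention. Letting $\varepsilon\to0$ and then enlarging $J$ gives

$$E_\theta\Big[1_{\mathcal R}(X)\,\frac{g_X(\mu)}{g_X(\psi_0)}\Big]\le\Pi_{\mathcal R}(\mu).$$

Integrate with respect to $w$ and divide by $P_\theta(\mathcal R)$ to obtain (6). Taking $\mathcal R$ to be the whole sample space gives $E_\theta[R_{post}]\le1$. ∎

## Appendix 3: Proof of Result 3

Put $\tau_i^2=c_i^2\sigma_i^2/n_i$, $\tau^2=\sum_i\tau_i^2$ and $\omega_i=\tau_i^2/\tau^2$. When $\psi=\psi_0$,

$$\hat\psi-\psi_0=\tau Z,\qquad s_i^2=\tau_i^2U_i,$$

where $Z\sim N(0,1)$ and the $U_i\sim\chi^2_{n_i-1}/(n_i-1)$ are independent.

Let $(Z',U')$ be an independent copy of $(Z,U)$. Each Student variable is a normal variable divided by $\sqrt{U_i'}$. So, given the data, $\sum_is_iT_i$ has the law of $Z'(\sum_is_i^2/U'_i)^{1/2}$, and

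$$p_{BF}=\Pr\Big(Z'^2\sum_i\omega_i\frac{U_i}{U'_i}\ge Z^2\;\Big|\;Z,U\Big). \tag{14}$$

The weighted arithmetic mean in (14) is at least the geometric mean $\prod_i(U_i/U'_i)^{\omega_i}$. Let $W=Z^2/\prod_iU_i^{\omega_i}$, and define $W'$ in the same way from $(Z',U')$. Then

$$p_{BF}\ge\Pr(W'\ge W\mid W).$$

The right side is uniform on $(0,1)$, because $W$ and $W'$ are independent with the same continuous law. This proves the bound.

As $\omega_1\to1$, (14) converges almost surely to the one-sample Student $p$-value, which is uniform. Hence the supremum is $\alpha$.

For $\alpha<1/2$, the one-sided posterior probability is at most $\alpha$ exactly when $\hat\psi>\psi_0$ and $p_{BF}\le2\alpha$. At $\psi=\psi_0$, the sign of $Z$ is independent of $p_{BF}$, so this event has probability at most $\alpha$. For fixed $(Z,U)$, lowering $\psi$ only raises the posterior probability. ∎

## Appendix 4: Proof of Result 4

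(a) The first inequality is (5). For the effect $-\psi$ and null value $-\psi_0$, the probability in (2) is $1-q_{\psi_0}$; there is no atom at the null value, as shown in Appendix 2. So (5), at level $1-\alpha$, gives $P_\theta(q_{\psi_0}\ge\alpha)\le1-\alpha$.

(b) Let $\hat\psi=\sum_ic_iG_i^{-1}(X_i/n_i)$, which is finite with probability tending to one. By the delta method, $Z_n=(\hat\psi-\psi_0)/\sigma$ converges in law to $Z\sim N(0,1)$. By the normal approximation to the beta distribution, the conditional law of $(\Psi_X-\hat\psi)/\sigma$ converges weakly to $N(0,1)$ in probability.

Log-concave densities that converge weakly to a normal law converge uniformly to its density (Cule and Samworth, 2010). Therefore

$$p_{\psi_0}(X)=\Phi(-Z_n)+o_P(1),\qquad R_{post}(X)=e^{tZ_n-t^2/2}+o_P(1).$$

The first relation gives $P_\theta(\mathcal R)\to\alpha$.

The limit $e^{tZ-t^2/2}$ has mean one. Fatou's lemma and Result 2 then give $E_\theta[R_{post}]\to1$, so the nonnegative variables $R_{post}$ are uniformly integrable. It follows that

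$$E_\theta[R_{post}1_{\mathcal R}]\to E\big[e^{tZ-t^2/2}\,1\{Z\ge z_\alpha\}\big]=\Phi(t-z_\alpha).$$

Dividing by $P_\theta(\mathcal R)$ completes the proof. ∎

## References

Altham, P.M.E. (1969). Exact Bayesian analysis of a 2×2 contingency table, and Fisher's "exact" significance test. *Journal of the Royal Statistical Society B* **31**, 261–269.

Banerjee, S.K. (1960). Approximate confidence interval for linear functions of means of $k$ populations when the population variances are not equal. *Sankhyā* **22**, 357–358.

Bartlett, M.S. (1936). The information available in small samples. *Proceedings of the Cambridge Philosophical Society* **32**, 560–566.

Bayarri, M.J., Benjamin, D.J., Berger, J.O., Sellke, T.M. (2016). Rejection odds and rejection ratios: A proposal for statistical practice in testing hypotheses. *Journal of Mathematical Psychology* **72**, 90–103. arXiv:1512.08552.

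Berger, J.O., Liseo, B., Wolpert, R.L. (1999). Integrated likelihood methods for eliminating nuisance parameters. *Statistical Science* **14**, 1–28.

Cule, M., Samworth, R. (2010). Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. *Electronic Journal of Statistics* **4**, 254–270.

Dass, S., Berger, J. (2003). Unified conditional frequentist and Bayesian testing of composite hypotheses. *Scandinavian Journal of Statistics* **30**, 193–210.

Fay, M.P., Proschan, M.A., Brittain, E. (2015). Combining one-sample confidence procedures for inference in the two-sample case. *Biometrics* **71**, 146–156.

Fisher, R.A. (1935). The fiducial argument in statistical inference. *Annals of Eugenics* **6**, 391–398.

Fraser, D.A.S. (2011). Is Bayes posterior just quick and dirty confidence? *Statistical Science* **26**, 299–316.

Gaffke, N. (2005). Three test statistics for a nonparametric one-sided hypothesis on the mean of a nonnegative variable. *Mathematical Methods of Statistics* **14**, 451–467.

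Grünwald, P., de Heide, R., Koolen, W. (2024). Safe testing. *Journal of the Royal Statistical Society B* **86**, 1091–1128.

Hao, Y., Grünwald, P. (2024). E-values for exponential families: The general case. arXiv:2409.11134.

Jeffreys, H. (1940). Note on the Behrens–Fisher formula. *Annals of Eugenics* **10**, 48–51.

Karlin, S. (1968). *Total Positivity*. Stanford University Press.

Martin, R. (2024). Which statistical hypotheses are afflicted with false confidence? In *Belief Functions: Theory and Applications*. Springer.

Pérez-Ortiz, M.F., Lardy, T., de Heide, R., Grünwald, P. (2024). E-statistics, group invariance and anytime-valid testing. *Annals of Statistics* **52**, 1410–1432.

Robinson, G.K. (1976). Properties of Student's $t$ and of the Behrens–Fisher solution to the two means problem. *Annals of Statistics* **4**, 963–971.

Tang, S., Tsui, K.-W. (2007). Distributional properties for the generalized $p$-value for the Behrens–Fisher problem. *Statistics & Probability Letters* **77**, 1–8.

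Turner, R., Ly, A., Grünwald, P. (2024). Generic e-variables for exact sequential $k$-sample tests that allow for optional stopping. *Journal of Statistical Planning and Inference* **230**, 106116.

Vlassis, N., Thomas, P.S. (2026). An exact distribution-free test for means of nonnegative random variables. arXiv preprint.

Welch, B.L., Peers, H.W. (1963). On formulae for confidence points based on integrals of weighted likelihoods. *Journal of the Royal Statistical Society B* **25**, 318–329.
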